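\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\ii}{{\rm i}}
\newcommand{\Ao}{\mathring A}
\newcommand{\Area}{\operatorname{Area}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\title[Complete families of CMC surfaces]{Complete families of CMC surfaces and first eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we give a short proof of the theorem of Charlton, Heller, Heller and Traizet that the Lawson surface $\xi_{1,g}$ lies in a complete family of embedded constant mean curvature (CMC) surfaces parametrized by their conformal type. Their proof uses loop groups and requires $g$ to be large. Ours is a continuity argument and works for every $g\geq 2$. It rests on a single property: the components of the Gauss map are first eigenfunctions of the Jacobi operator among maps with the same symmetries. This property is open and closed, and it implies non-degeneracy, compactness and embeddedness.
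\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Closed embedded CMC surfaces of genus $g\geq2$ in the round $3$-sphere are hard to construct, and it is harder still to follow them in families. The basic examples are the minimal surfaces $\xi_{1,g}$, which Lawson \cite{Lawson} built from solutions of the Plateau problem. Kapouleas and Wiygul \cite{KW} proved that their only Jacobi fields come from isometries, so each has a local CMC deformation. The numerical experiments of Heller and Schmitt \cite{HS} indicate that this deformation continues all the way to a doubly covered sphere.

For large $g$ this was proved by Charlton, Heller, Heller and Traizet \cite{CHHT}, building on \cite{HHT,HHT2}. They use the DPW method and solve a monodromy problem in a loop group by the implicit function theorem at $g=\infty$. The proof involves the Iwasawa decomposition and the character variety of the $4$-punctured sphere. It also needs an expansion in $\varphi$ and $\varphi\log\varphi$ to make the range of $g$ independent of the conformal parameter $\varphi$, and iterated integrals to find the sign of the mean curvature. Recently Heller and Heller \cite{HH} showed, again for large $g$, that these surfaces minimize the Willmore energy in their conformal classes. We are not aware of another construction of the complete family.

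We prove the existence theorem \cite[Theorem 1]{CHHT} without these tools and for all $g\geq2$. For $\varphi\in(0,\frac\pi2)$ let $M_{g,\varphi}$ be the compact Riemann surface of genus $g$ given by
\begin{equation}\label{eq:curve}
y^{g+1}=\frac{(z-p_1)(z-p_3)}{(z-p_2)(z-p_4)},\qquad p_1=-p_3=e^{\ii\varphi},\quad p_4=-p_2=e^{-\ii\varphi}.
\end{equation}

\begin{theorem}[Existence]\label{MT}
Let $g\geq2$. There is a smooth family of conformal CMC embeddings $f_{g,\varphi}\colon M_{g,\varphi}\to\Sp^3$, $\varphi\in(0,\frac\pi2)$, with the following properties.
\begin{itemize}
\item As $\varphi$ tends to $0$ or $\frac\pi2$, the surfaces converge to a doubly covered geodesic $2$-sphere, smoothly away from the $2g+2$ branch points of the double covering $y$. In particular, the family has no extension in the space of immersions.
\item $f_{g,\varphi}$ and $f_{g,\frac\pi2-\varphi}$ differ by a reparametrization and an orientation reversing isometry of $\Sp^3$.
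\item $f_{g,\frac\pi4}$ parametrizes the Lawson surface $\xi_{1,g}$.
\item The mean curvature of $f_{g,\varphi}$ vanishes exactly when $\varphi=\frac\pi4$.
\end{itemize}
\end{theorem}

\begin{remark}
Equation \eqref{eq:curve} is the curve defined in \cite[Section 2.3]{CHHT} and used in the proofs there. In the statement of \cite[Theorem 1]{CHHT}, $p_3$ and $p_4$ are printed in exchanged positions. The precise form of the first item is Proposition \ref{prop:limit}: the branch points merge in pairs and, as in \cite[Section 4.5]{CHHT}, both sheets converge to conformal parametrizations of the same great sphere.
\end{remark}

The proof also gives information on the Willmore energy $\W(f)=\int(H^2+1)\,dA$. Here $G$ is the reflection group of Section \ref{ssec:surface}.

\begin{theorem}[Energy]\label{MT2}
For $g\geq 2$, the function $\W(f_{g,\varphi})$ decreases strictly on $(0,\frac\pi4]$ from $8\pi$ to $\Area(\xi_{1,g})$. Each $f_{g,\varphi}$ minimizes $\W$ among $G$-equivariant conformal immersions of $M_{g,\varphi}$.
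\end{theorem}

The expansions in $1/g$ and the multiple zeta values of \cite{CHHT} are not treated here.

The idea is to look at the Gauss map $\Psi=f\wedge N$, whose components are the Jacobi fields coming from isometries. We call $f$ \emph{admissible} if the quadratic form of the Jacobi operator is non-negative on $G$-equivariant maps into $\Lambda^2\R^4$. The Lawson surface is admissible. The condition is clearly closed, and it is open because first eigenvalues are simple. Simplicity also shows that $f$ has no infinitesimal symmetric CMC deformation fixing the conformal type, so the implicit function theorem applies. Finally, we test the quadratic form with a map built from the meromorphic function $yz$, which has degree $g+3$. This gives exactly $\W<8\pi$, hence embeddedness. The same test map, multiplied by a cut-off function, gives compactness.

Several ingredients are borrowed. The curve \eqref{eq:curve} and the symmetries are those of \cite{CHHT}. The harmonicity of the Gauss map goes back to Ruh and Vilms \cite{RV}, and for minimal $f$ the map $\Psi$ is the bipolar surface of \cite{Lawson}. Positivity as a source of minimality and uniqueness for harmonic maps into spheres appears in \cite{SS}. First eigenfunctions are tied to area and Willmore energy in \cite{LY,MR1,KKMS,KuW}, and meromorphic test functions for the Jacobi operator are used in \cite{RR}. Our treatment of $\xi_{1,g}$ is a small instance of the cutting and nodal domain arguments of \cite{MR2,KW}, although the index computation of \cite{KW} is not needed. In Section \ref{sec:derivatives} we compare the second variations of area and energy as in \cite{EM}. The bound $\Area(\xi_{1,g})<8\pi$ is due to Kusner \cite{Kusner}. What we believe to be new is the use of admissibility along the whole family, together with the test map $yz$.

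Section \ref{sec:prelim} describes the Gauss map, the symmetries and the conformal type. The family is constructed in Section \ref{sec:family} and its limit is identified in Section \ref{sec:limit}. Section \ref{sec:derivatives} deals with the mean curvature and the energy. Two lemmas of a standard kind are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}

Throughout, $g\geq2$ is fixed. We write $n=g+1$, $\omega=e^{2\pi\ii/n}$ and $M_\varphi=M_{g,\varphi}$.

\subsection{The Gauss map}
Let $f\colon M\to\Sp^3\subset\R^4$ be an immersion of a closed oriented surface of genus $g$. Let $N$ be its unit normal and $A=-dN$ its shape operator, with eigenvalues $\kappa_1,\kappa_2$, trace $2H$ and trace-free part $\Ao$. The Jacobi operator and its quadratic form are
\[
L=\Delta+|A|^2+2,\qquad Q(\eta)=\int_M\big(|d\eta|^2-(|A|^2+2)|\eta|^2\big)\,dA .
\]
They act on vector valued functions componentwise, and eigenvalues are always those of $-L$. If $H$ is constant, a variation with normal speed $\psi$ has $2\dot H=L\psi$. If $H=0$, then $Q(\psi)$ is the second variation of area.

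The Gauss map is $\Psi=f\wedge N\colon M\to\Sp^5\subset\Lambda^2\R^4$. From $\Delta f=2HN-2f$ and $\Delta N=2Hf-|A|^2N-2\nabla H$ we get
\begin{equation}\label{eq:RV}
|d\Psi|^2=|A|^2+2,\qquad L\Psi=\Delta\Psi+|d\Psi|^2\Psi=-2f\wedge\nabla H .
\end{equation}
So $\Psi$ is harmonic when $H$ is constant. The Gauss curvature is $K=1+\kappa_1\kappa_2$, so $|A|^2+2=4(H^2+1)-2K$ and
\begin{equation}\label{eq:energy}
\int_M|d\Psi|^2dA=4\W(f)+8\pi(n-2).
\end{equation}

We need the Li--Yau inequality \cite{LY} with a boundary term, compare \cite{Simon}. It is proved in Appendix \ref{app:LY}.

\begin{lemma}\label{lem:LY}
Let $f\colon\Sigma\to\Sp^3$ be an immersion of a compact surface, possibly with boundary, and let $x\notin f(\partial\Sigma)$. Then
\[
4\pi\,\#f^{-1}(x)\leq\W(f)+2\int_{\partial\Sigma}\frac{ds}{|f-x|}.
\]
\end{lemma}

\subsection{The Riemann surface and its symmetries}\label{ssec:surface}
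After multiplying $y$ by a constant of modulus one, \eqref{eq:curve} becomes
\[
M_\varphi\colon\quad y^n+z^2=e^{2\ii\varphi}(1+y^nz^2),\qquad (y,z)\in\C P^1\times\C P^1 .
\]
On $\R^4=\C^2$ we use the coordinates $w=x_1+\ii x_2$ and $v=x_3+\ii x_4$. Consider four reflections, acting on $\Sp^3$ and on $M_\varphi$ by
\[
\begin{array}{c|cccc}
&r_1&r_2&r_3&r_4\\ \hline
(w,v)\mapsto&(\bar w,v)&(w,-\bar v)&(w,\bar v)&(\omega\bar w,v)\\
(y,z)\mapsto&(\bar y,1/\bar z)&(1/\bar y,-\bar z)&(1/\bar y,\bar z)&(\omega\bar y,1/\bar z).
\end{array}
\]
They generate a group $G$ of order $8n$, with fundamental domains
\begin{align*}
T&=\{0\leq\arg w\leq\tfrac\pi n,\ 0\leq\arg v\leq\tfrac\pi2\}\subset\Sp^3,\\
R&=\{|y|,|z|\leq1,\ 0\leq\arg y\leq\tfrac\pi n,\ 0\leq\arg z\leq\tfrac\pi2\}\subset M_\varphi .
\end{align*}
Indeed, $z$ is the quotient map by $y\mapsto\omega y$, and it maps $R$ homeomorphically onto a quarter disc. Thus $R$ is a quadrilateral with vertices $z=e^{\ii\varphi},\ii,0,1$. Its sides, in cyclic order, are $S_1,\dots,S_4$, where $S_j$ is fixed by $r_j$. The stabilizer of a point of $R$ is generated by the $r_j$ that fix it. To compare different values of $\varphi$ we use a smooth equivariant trivialization of the family $M_\varphi$ which preserves $R$.

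The formulas
\[
\iota(w,v)=(e^{\ii\pi/n}\bar w,\ii\bar v),\qquad \iota(y,z)=(e^{\ii\pi/n}\bar y,\ii\bar z)
\]
define a half-turn of $\Sp^3$ and an anti-holomorphic map $M_\varphi\to M_{\frac\pi2-\varphi}$. They preserve $T$ and $R$, and they conjugate $r_1$ to $r_4$ and $r_2$ to $r_3$.

\begin{definition}
An immersion $f\colon M_\varphi\to\Sp^3$ is symmetric if it is $G$-equivariant and $f(R)\subset T$.
\end{definition}

For an equivariant immersion, $r_j$ acts along $S_j$ as the reflection in the conormal, so it fixes $N$ there. Hence $N$ and $\Psi$ are equivariant. As representations of $G$,
\begin{equation}\label{eq:split}
\begin{split}
\R^4&=\C\oplus\R e_3\oplus\R e_4,\\
\Lambda^2\R^4&=\R\,e_1\wedge e_2\ \oplus\ \R\,e_3\wedge e_4\ \oplus\ \C\wedge e_3\ \oplus\ \C\wedge e_4 .
\end{split}
\end{equation}
Let $\Psi^1,\dots,\Psi^4$ be the components of $\Psi$ in this order. At a vertex of $R$, the vectors $f$ and $N$ span the plane fixed by the two adjacent reflections. So, up to sign, $\Psi$ takes the following values:
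\begin{equation}\label{eq:corners}
\begin{array}{c|cccc}
\text{vertex}&S_2\cap S_3&S_4\cap S_1&S_3\cap S_4&S_1\cap S_2\\ \hline
\Psi&e_1\wedge e_2&e_3\wedge e_4&e^{\ii\pi/n}\wedge e_3&e_1\wedge e_4 .
\end{array}
\end{equation}
Thus \emph{each $\Psi^j$ is the only non-zero component at one of the vertices}.

Each summand $E$ in \eqref{eq:split} is either $\R$, with all $r_j$ acting by signs, or $\C$, with $r_1,r_4$ acting as on $w$ and $r_2,r_3$ acting by signs. Put $\mathcal C=[0,\infty)$ in the first case and $\mathcal C=\{0\leq\arg\leq\frac\pi n\}$ in the second. The next lemma is proved in Appendix \ref{app:PF}. Its proof uses $n\geq3$.

\begin{lemma}\label{lem:PF}
Let $M_\varphi$ carry a $G$-invariant metric and a smooth $G$-invariant function $V$. The first eigenvalue of $-\Delta-V$ on equivariant maps $M_\varphi\to E$ is simple. An eigenfunction which maps $R$ into $\mathcal C$ is a first eigenfunction.
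\end{lemma}

\subsection{The conformal type}\label{ssec:type}
The quadratic differential
\[
q=\frac{y^{n-2}\,dy^2}{y^{2n}-2\cos(2\varphi)y^n+1}
\]
is holomorphic on $M_\varphi$. Its only zeros are the four points $y=0,\infty$, each of order $n-2$. The function $-\frac12(y^n+y^{-n})$ maps $R$ onto the upper half plane, with vertices $\infty,-1,-\cos 2\varphi,1$. In this variable $\zeta=s_1+\ii s_2=\int\sqrt q$ is the Schwarz--Christoffel map of $R$ onto a rectangle $[0,a]\times[0,b]$, with $S_4=\{s_1=0\}$ and $S_2=\{s_1=a\}$. By the classical relation between cross ratio and modulus, $\varphi\mapsto b/a$ is a diffeomorphism from $(0,\frac\pi2)$ onto $(0,\infty)$.

Let $h$ be any $G$-invariant metric on the smooth surface $M_\varphi$. The modulus of $(R,h)$ is
\[
m(h)=\min\Big\{\int_R|du|_h^2\,dA_h\ :\ u=0\text{ on }S_4,\ u=1\text{ on }S_2\Big\}.
\]
By the Lax--Milgram lemma, $m$ is a smooth function of $h\in C^0$. It equals $b/a$ for exactly one parameter $\varphi'$, which we call the \emph{conformal type} of $h$.

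For smooth $h$, the Riemann mapping theorem and Schwarz reflection give a unique equivariant conformal diffeomorphism $M_{\varphi'}\to(M_\varphi,h)$ preserving $R$. This map is homotopic to the identity, so it is the harmonic map in that homotopy class for the hyperbolic metrics. Hyperbolic metrics and harmonic diffeomorphisms between them depend smoothly on parameters \cite{Tromba,EL}. Hence the map depends smoothly on $t$ if $h=h_t$ does.

\begin{lemma}\label{lem:type}
Let $f\colon M_\varphi\to\Sp^3$ be a symmetric conformal CMC immersion. For small $G$-invariant $\psi\in C^{2,\alpha}$, let $\Phi(\psi)$ be the conformal type of the normal graph $f^\psi=\cos\psi\,f+\sin\psi\,N$.
\begin{enumerate}
\item There is a constant $c\neq0$ with $(\kappa_1-\kappa_2)\,dA=c\,|q|$, for a suitable ordering of the principal curvatures.
\item $\Phi$ is smooth and $d\Phi_0(\psi)=C\int\psi|\Ao|^2dA$ with $C\neq0$.
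\item If $\psi$ is smooth and invariant with $\int\psi|\Ao|^2dA=0$, then $\psi$ is the normal speed of a smooth variation of $f$ through equivariant conformal immersions $f_t\colon M_\varphi\to\Sp^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Hopf differential is holomorphic and invariant under $y\mapsto\omega y$. So it vanishes to order at least $n-2$ at $y=0,\infty$, and is a constant multiple of $q$. The constant is real because of $r_1$, and non-zero because $f$ is not totally umbilic. Thus $s_1,s_2$ are curvature line coordinates, and (1) follows.

For the induced metric $h$, the minimizer in $m(h)$ is $u=s_1/a$. Since $\dot h=-2\psi\,h(A\cdot,\cdot)$, we obtain (2) from
\[
\dot m=\frac1{a^2}\int_R\psi(\kappa_1-\kappa_2)\,ds_1ds_2=\frac1{a^2c}\int_R\psi(\kappa_1-\kappa_2)^2\,dA .
\]

In (3) we have $d\Phi_0(\psi)=0$ and $d\Phi_0(1)\neq0$. So there are constants $k(t)=O(t^2)$ with $\Phi(t\psi+k(t))=\varphi$. Let $f_t$ be the conformal reparametrization of the normal graph of $t\psi+k(t)$.
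\end{proof}

\section{A complete family of admissible surfaces}\label{sec:family}

\begin{definition}
A symmetric conformal CMC immersion $f\colon M_\varphi\to\Sp^3$ is admissible if $Q(\eta)\geq0$ for all equivariant $\eta\colon M_\varphi\to\Lambda^2\R^4$.
\end{definition}

By \eqref{eq:RV} and \eqref{eq:corners}, each $\Psi^j$ is a non-zero solution of $L\Psi^j=0$. So $f$ is admissible if and only if $0$ is the first eigenvalue for each of the four summands of $\Lambda^2\R^4$. By Lemma \ref{lem:PF}, $\Psi^j$ then spans the corresponding eigenspace.

\subsection{The test map}
Let $\Lambda^2\R^4=\Lambda_+\oplus\Lambda_-$ be the splitting into self-dual and anti-self-dual parts. Reflections exchange the two summands. Identify $\Lambda_+$ isometrically with $\R\oplus\C$, so that the self-dual part of $(w,v)\wedge(w',v')$ is
\[
\tfrac1{\sqrt2}\big(\Im(\bar ww'+\bar vv'),\ wv'-vw'\big).
\]
The orientation preserving subgroup $G^+\subset G$ is generated by $r_4r_1$, $r_2r_3$ and $r_1r_3$. These send $(t,u)\in\Lambda_+$ to $(t,\omega u)$, $(t,-u)$ and $(-t,\bar u)$, and they send the function $yz$ to $\omega yz$, $-yz$ and $1/(yz)$. Therefore
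\[
\nu=\frac{(1-|yz|^2,\ 2yz)}{1+|yz|^2}\colon M_\varphi\to\Sp^2\subset\Lambda_+
\]
is $G^+$-equivariant, and
\[
\Xi=\tfrac1{\sqrt2}(\nu+r_1\circ\nu\circ r_1)\colon M_\varphi\to\Sp^5\subset\Lambda^2\R^4
\]
is $G$-equivariant. The function $y$ has $2$ zeros and $z$ has $n$ zeros, and none of these is a pole of the other function. So $yz$ has degree $n+2$ and
\begin{equation}\label{eq:test}
\int|d\Xi|^2dA=\int|d\nu|^2dA=8\pi(n+2).
\end{equation}

\begin{proposition}\label{prop:8pi}
An admissible immersion $f$ has $\W(f)<8\pi$ and is an embedding.
\end{proposition}

\begin{proof}
By \eqref{eq:energy} and \eqref{eq:test}, $0\leq Q(\Xi)=32\pi-4\W(f)$. Suppose that equality holds. Then $\Xi$ minimizes $Q$, so $L\Xi=0$ and hence $L\nu=0$. As $|\nu|=1$, this gives $|d\nu|^2=|A|^2+2>0$ everywhere. Thus $yz$ is an unbranched covering of the sphere, which is impossible for $g>0$. Embeddedness follows from Lemma \ref{lem:LY}.
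\end{proof}

\subsection{The Lawson surface}
We recall the construction of \cite{Lawson}, in the form stated in \cite[Theorem 4.1 and Corollary 4.2]{KW}. Consider the tetrahedron
\[
T'=\{|\arg w|\leq\tfrac\pi{2n},\ \tfrac\pi4\leq\arg v\leq\tfrac{3\pi}4\}.
\]
Its four edges joining $\{v=0\}$ to $\{w=0\}$ bound an embedded area minimizing disc $D\subset T'$, which is invariant under $r_1$ and $r_2$. Reflected copies of $T'$ tile $\Sp^3$. Repeated half-turns about the edges of $\partial D$ place a copy of $D$ in every other tile, and the union of these copies is the smooth embedded surface $\xi_{1,g}$.

One of the four edges is
\[
\gamma(t)=(\cos t\,e^{\ii\pi/2n},\ \sin t\,e^{\ii\pi/4}),\qquad 0\leq t\leq\tfrac\pi2,
\]
and the half-turn about it is $\iota$. So $\xi_{1,g}$ is invariant under $r_1$, $r_2$ and $\iota$, hence under $G$. The fixed arcs of $r_1$ and $r_2$ cut $D$ into four triangles, one of which is $R_+=D\cap T$. Then $\xi_{1,g}\cap T=R_+\cup\iota R_+$ is a quadrilateral whose sides are fixed by $r_1,\dots,r_4$, in this cyclic order. As in Section \ref{ssec:type}, $\xi_{1,g}$ has a unique symmetric conformal parametrization $f$ by a unique $M_\varphi$. Since $\iota\circ f\circ\iota$ is another one, $\varphi=\frac\pi4$ and $\iota\circ f\circ\iota=f$.

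\begin{proposition}\label{prop:Lawson}
The Lawson surface is admissible.
\end{proposition}

\begin{proof}
We identify $R$ with its image. The triangle $R_+$ has sides $S_1,S_2,\gamma$, and $\iota R_+$ has sides $S_4,S_3,\gamma$. Let $Q_+$ be the form $Q$ with the integral taken over $R_+$.

\smallskip
\emph{Step 1: $Q_+(u)\geq0$ if $u\in H^1(R_+)$ vanishes on one of the three sides.}
For the side $\gamma$, extend $u$ evenly to $D$ and use the stability of $D$.

For the sides $S_1$ and $S_2$, consider the Jacobi fields
\[
J_1=\langle(\ii w,0),N\rangle,\qquad J_2=\langle(0,\ii v),N\rangle,
\]
which are the components $\Psi^1$ and $\Psi^2$. The function $J_j$ is odd under $r_j$ and even under $r_{3-j}$. It is also even under $\iota$, which reverses both $N$ and the Killing field. So $J_j$ vanishes on $S_j$ and satisfies the Neumann condition on the other two sides of $R_+$.

The normal bundle of $\gamma$ is spanned by $X_1=(\ii e^{\ii\pi/2n},0)$ and $X_2=(0,\ii e^{\ii\pi/4})$. As $D\subset T'$, the inner conormal of $D$ along $\gamma$ is $-\beta X_1+\alpha X_2$ with $\alpha,\beta\geq0$. For a suitable orientation, $N=\alpha X_1+\beta X_2$, so $J_1,J_2\geq0$ on $\gamma$.

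Hence $u=\min(J_j,0)$ vanishes on $\gamma\cup S_j$, and $Q_+(u)=0$ by integration by parts. If $u\neq0$, its even extension is a first Dirichlet eigenfunction of the stable disc $D$. This is impossible, because it vanishes on the interior arc $S_j$. So $J_j\geq0$ on $R_+$. Therefore $J_j$ is a first eigenfunction for its boundary conditions, which proves Step 1.

\smallskip
\emph{Step 2: the second Neumann eigenvalue $\mu$ of $R_+$ is positive.}
A second eigenfunction $u$ changes sign. Let $U_\pm$ be components of $\{\pm u>0\}$ in the closed triangle, and suppose $\mu\leq0$. If $U_\pm$ misses a side, then $u1_{U_\pm}$ vanishes on that side and $Q_+(u1_{U_\pm})\leq0$. By Step 1 it is then a first eigenfunction of a mixed problem, although it vanishes on the open set $U_\mp$. So $U_+$ and $U_-$ both meet all three sides. But a tripod in $U_+$ with one endpoint on each side cuts $R_+$ into three pieces, each meeting only two sides. The set $U_-$ lies in one of these pieces, a contradiction.

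\smallskip
\emph{Step 3: the four summands.}
Equivariant maps into $\R\,e_1\wedge e_2$ vanish on $S_1\cup S_4$, and those into $\R\,e_3\wedge e_4$ vanish on $S_2\cup S_3$. In both cases Step 1, applied to $R_+$ and $\iota R_+$, gives $Q\geq0$.

An equivariant map $\eta$ into $\C\wedge e_4\cong\C$ vanishes on $S_3$, and $\Im\eta$ vanishes on $S_1$. So Step 1 gives $Q(\eta)\geq8n\,Q_+(\Re\eta)$. Suppose there is an eigenfunction $\eta_1$ with negative eigenvalue. Choose $\eta=c_1\eta_1+c_2\Psi^4\neq0$ such that $\Re\eta$ is orthogonal on $R_+$ to the first Neumann eigenfunction. Then
\[
c_1^2\,Q(\eta_1)=Q(\eta)\geq8n\,\mu\int_{R_+}(\Re\eta)^2dA .
\]
Hence $c_1=0$ and $\Re\Psi^4=0$ on $R_+$. This contradicts \eqref{eq:corners} at the vertex $S_1\cap S_2$. The summand $\C\wedge e_3$ follows by applying $\iota$.
\end{proof}

\subsection{Local deformations}

\begin{proposition}\label{prop:IFT}
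Every admissible $f\colon M_\varphi\to\Sp^3$ lies in a smooth family of admissible immersions of $M_{\varphi'}$, for $\varphi'$ near $\varphi$. This family contains all symmetric conformal CMC immersions that are sufficiently close to $f$ in the smooth topology.
\end{proposition}

\begin{proof}
On $G$-invariant functions consider the map
\[
C^{2,\alpha}\times\R\to C^{0,\alpha}\times\R,\qquad(\psi,\lambda)\mapsto\big(H(f^\psi)-\lambda,\ \Phi(\psi)\big),
\]
defined near $(0,H)$. Its differential $(\psi,\lambda)\mapsto(\frac12L\psi-\lambda,\,d\Phi_0(\psi))$ is Fredholm of index zero. We show that it is injective.

Let $(\psi,\lambda)$ be in the kernel, and let $f_t$ be the conformal variation given by Lemma \ref{lem:type}(3). Its mean curvature is $H+t\lambda+O(t^2)$. So \eqref{eq:RV} and conformal invariance give, in the metric of $f$,
\[
\Delta\Psi_t+|d\Psi_t|^2\Psi_t=O(t^2).
\]
Differentiating, we see that $L\dot\Psi$ is pointwise a multiple of $\Psi$. As $\dot\Psi\perp\Psi$, we get $Q(\dot\Psi)=0$. By admissibility, $\dot\Psi=\sum c_j\Psi^j$ with constants $c_j$, and then
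\[
0=\langle\dot\Psi,\Psi\rangle=\sum_{j=1}^4 c_j|\Psi^j|^2 .
\]
Evaluating at the four vertices \eqref{eq:corners} shows that all $c_j$ vanish. Write $\dot f=\psi N+X$ with $X$ tangential. Then
\[
0=\dot\Psi=X\wedge N-f\wedge(\nabla\psi+AX),
\]
so $X=0$ and $\psi$ is constant. Since $\int\psi|\Ao|^2dA=0$, we conclude that $\psi=0$ and $\lambda=0$.

By the inverse function theorem and elliptic regularity, the invariant CMC graphs near $f$ form a smooth curve parametrized by the conformal type $\varphi'$. We parametrize them conformally. Every equivariant immersion near $f$ is a reparametrized invariant graph, so the uniqueness claim follows.

These graphs are embedded because $f$ is. An equivariant embedding cannot map an interior point of $R$ to a mirror of $G$, as that point would be fixed by a reflection. So the graphs are symmetric. Finally, for each summand of $\Lambda^2\R^4$ the second eigenvalue of $f$ is positive by Lemma \ref{lem:PF}, and it remains positive nearby. Since $0$ is always an eigenvalue, it remains the first one.
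\end{proof}

\subsection{Compactness}
We treat the degenerate case $\varphi\to0$ at the same time. The function $y$ maps each sheet $M_\varphi^\pm=\{\pm\Re z>0\}$ biholomorphically onto $\C P^1$ minus the $n$ slits $\{|y|=1,\ |\arg y^n|\leq2\varphi\}$. The endpoints of the slits are the $2g+2$ branch points of $y$. As $\varphi\to0$, these domains exhaust
\[
\Omega=\C P^1\setminus\{y^n=1\},
\]
and $z\to\pm1$ on compact subsets of $\Omega$. We use $y$ to identify such subsets with subsets of $M^+_\varphi$.

\begin{lemma}\label{lem:compact}
Let $f_k\colon M_{\varphi_k}\to\Sp^3$ be admissible, with $\varphi_k\to\varphi_*\in[0,\frac\pi2)$. Put $Y=M_{\varphi_*}$ if $\varphi_*>0$ and $Y=\Omega$ if $\varphi_*=0$. On compact subsets of $Y$, a subsequence converges either uniformly to a constant or smoothly to a conformal CMC immersion.
\end{lemma}

\begin{proof}
Near any $x\in Y$, one of $y^{\pm1},z^{\pm1}$ is a holomorphic chart for all large $k$, and in this chart the test maps $\Xi_k$ converge smoothly. For a $G$-invariant Lipschitz function $\chi$, the inequality $Q(\chi\Xi_k)\geq0$ reads
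\begin{equation}\label{eq:cutoff}
\int\chi^2|d\Psi_k|^2dA\leq\int\big(|d\chi|^2+\chi^2|d\Xi_k|^2\big)\,dA .
\end{equation}
Given $\varepsilon>0$, choose a logarithmic cut-off function $\chi_0\geq 0$ in the chart, equal to $1$ near $x$, such that the right hand side with $\chi_0$ in place of $\chi$ is less than $\varepsilon$ for all large $k$. Applying \eqref{eq:cutoff} to $\chi=\max_{r\in G}\chi_0\circ r$ shows that $\Psi_k$ has energy less than $8n\varepsilon$ on a fixed disc around $x$.

By the $\varepsilon$-regularity theorem of Sacks and Uhlenbeck \cite{SU}, harmonic maps from a disc into $\Sp^5$ with sufficiently small energy satisfy a uniform gradient bound on the disc of half the radius. Write the induced metric as $e^{2u_k}$ times the flat metric of the chart, whose Laplacian is $\Delta_0$. Then \eqref{eq:RV} gives
\[
(|A_k|^2+2)\,e^{2u_k}\leq C\quad\text{near }x .
\]
Hence $u_k$ is locally bounded above, and $H_ke^{u_k}$ and $\Delta_0u_k=-K_ke^{2u_k}$ are locally bounded.

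As $Y$ is connected, Harnack's inequality leaves two cases along a subsequence. If $u_k\to-\infty$ locally uniformly, then $f_k$ subconverges to a constant. Otherwise $u_k$ is locally bounded, and so $H_k$ is bounded. The right hand side of $\Delta_0f_k=2e^{2u_k}(H_kN_k-f_k)$ is a polynomial in $H_k$, $f_k$ and $df_k$, so elliptic estimates bound all derivatives of $f_k$. A subsequence converges smoothly, and the lower bound on $u_k$ makes the limit an immersion.
\end{proof}

\subsection{Building the family}

\begin{proposition}\label{prop:family}
There is a smooth family of admissible embeddings $f_\varphi\colon M_\varphi\to\Sp^3$, $\varphi\in(0,\frac\pi2)$, such that $f_{\frac\pi4}$ is the Lawson surface and $f_{\frac\pi2-\varphi}=\iota\circ f_\varphi\circ\iota$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:IFT}, two smooth families of admissible immersions that agree at one parameter agree on their common interval. With Proposition \ref{prop:Lawson} we obtain a family through the Lawson surface on a maximal open interval $I\subset(0,\frac\pi2)$.

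Suppose $I$ has an endpoint $\varphi_*\in(0,\frac\pi2)$, and apply Lemma \ref{lem:compact} to a sequence $\varphi_k\to\varphi_*$. The limit is equivariant and $G$ fixes no point of $\Sp^3$, so the limit is not constant. It is therefore an immersion, and it is admissible because the convergence is smooth. The local family through it contains $f_{\varphi_k}$ for large $k$, so it extends our family beyond $\varphi_*$. This contradiction shows that $I=(0,\frac\pi2)$.

Since $\iota$ normalizes $G$ and preserves $R$ and $T$, the maps $\iota\circ f_{\frac\pi2-\varphi}\circ\iota$ also form a family of admissible immersions. It agrees with $f_\varphi$ at $\frac\pi4$, hence everywhere. All members are embedded by Proposition \ref{prop:8pi}.
\end{proof}

Composing with $r_1$, we see that $f_\varphi$ and $f_{\frac\pi2-\varphi}$ differ by the biholomorphism $(y,z)\mapsto(e^{\ii\pi/n}y,\ii/z)$ and the orientation reversing isometry $(w,v)\mapsto(e^{\ii\pi/n}w,\ii\bar v)$. With $f_{g,\varphi}=f_\varphi$, this proves the existence statement and the second and third items of Theorem \ref{MT}.

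\section{Degenerating conformal type}\label{sec:limit}

By symmetry it suffices to let $\varphi\to0$. The maps
\[
P^\pm(y)=\frac{\big(2y,\ \pm\ii(1-|y|^2)\big)}{1+|y|^2}
\]
are conformal parametrizations of the great sphere $\{x_3=0\}$.

\begin{proposition}\label{prop:limit}
As $\varphi\to0$, the difference $f_\varphi-P^\pm(y)$ tends to zero uniformly on the sheet $M_\varphi^\pm$, and smoothly over compact subsets of $\Omega$. Moreover $\W(f_\varphi)\to8\pi$.
\end{proposition}

\begin{proof}
We first show that the necks shrink to points. Fix a small $\delta>0$, and let $\varphi$ be so small that the slit through $y=1$ lies in $\{|y-1|<\delta\}$. Let $\ell(\rho)$ be the total length of the images of the two circles $\{|y-1|=\rho\}\subset M_\varphi$. By the Cauchy--Schwarz inequality,
\[
\int_\delta^{\sqrt\delta}\frac{\ell(\rho)^2}{4\pi\rho}\,d\rho\leq\Area(f_\varphi)<8\pi .
\]
So there is $\rho\in(\delta,\sqrt\delta)$ with $\ell=\ell(\rho)\leq8\pi|\log\delta|^{-1/2}$.

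The neck $Z=\{|y-1|\leq\rho\}\subset M_\varphi$ is connected. Its $n\geq3$ rotated copies are disjoint, so it has Willmore energy less than $\frac{8\pi}3$. By Lemma \ref{lem:LY}, every point of $f_\varphi(Z)$ lies within distance $\ell$ of $f_\varphi(\partial Z)$. Hence $f_\varphi(Z)$ has diameter at most $6\ell$.

Now $Z$ contains the side $S_2$. One endpoint of $S_2$ is mapped to a point with $w\geq0$, and the other to a point with $v=0$. So $f_\varphi(Z)$ lies within $O(\ell)$ of $(1,0)$. Rotating, we get for each $j$
\begin{equation}\label{eq:neck}
\lim_{\delta\to0}\ \limsup_{\varphi\to0}\ \sup_{|y-\omega^j|\leq\delta}\big|f_\varphi-(\omega^j,0)\big|=0 .
\end{equation}

Take any sequence $\varphi_k\to0$, and let $f_0\colon\Omega\to\Sp^3$ be a limit given by Lemma \ref{lem:compact}. By \eqref{eq:neck}, $f_0$ extends continuously to $\C P^1$ with $f_0(\omega^j)=(\omega^j,0)$, and the convergence is uniform on $M^+_{\varphi_k}$. In particular $f_0$ is not constant, so it is an immersion on $\Omega$ and the convergence there is smooth.

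The integral of $|\kappa_1-\kappa_2|\leq|A|^2+2$ is bounded, by \eqref{eq:energy} and Proposition \ref{prop:8pi}. On the other hand $\int|q|\to\infty$, because the limit $y^{n-2}dy^2/(y^n-1)^2$ has double poles. So the constant $c$ of Lemma \ref{lem:type}(1) tends to zero, and $f_0$ is totally umbilic. Thus $f_0$ is a non-constant holomorphic or anti-holomorphic map from $\C P^1$ onto a round sphere $\Sigma$. Every round sphere has Willmore energy $4\pi$, and each sheet carries half of the energy of $f_{\varphi_k}$. Therefore
\[
4\pi\,|\deg f_0|\leq\tfrac12\liminf\W(f_{\varphi_k})\leq4\pi .
\]
It follows that $f_0$ is a diffeomorphism and that $\W(f_{\varphi_k})\to8\pi$.

The sphere $\Sigma$ contains $n\geq3$ points of the great circle $\{v=0\}$, so it is a great sphere. The closure of $M^+_\varphi$ is the orbit of $R$ under $\langle r_1,r_3,r_4\rangle$, so it is mapped into $\{x_3\geq0\}$. Hence $\Sigma=\{x_3=0\}$. The point $f_0(0)$ lies in $\Sigma\cap T\cap\{w=0\}$, so it equals $(0,\ii)$. The conformal diffeomorphisms $f_0$ and $P^+$ therefore agree at $0$ and at all $\omega^j$, which forces $f_0=P^+$.

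The limit does not depend on the sequence, so the whole family converges. The claim for $M_\varphi^-$ follows by applying $r_2r_3$.
\end{proof}

If the family extended to $\varphi=0$ in the space of immersions, the limit would immerse a closed surface of genus $g>0$ in a $2$-sphere, which is impossible. This proves the first item of Theorem \ref{MT}.

\section{First order derivatives}\label{sec:derivatives}

Choose $N$ continuously along the family. Let $\psi=\langle\partial_\varphi f_\varphi,N\rangle$ be the normal speed, and let a prime denote $d/d\varphi$. Then $L\psi=2H'$ and $d\Phi_0(\psi)=1$. By Lemma \ref{lem:type}(2), the continuous function
\[
k(\varphi)=\frac{\int\psi|\Ao|^2dA}{\int|\Ao|^2dA}
\]
has no zeros, so it has constant sign on $(0,\frac\pi2)$.

\subsection{Mean curvature}

\begin{proposition}\label{prop:H}
The mean curvature of $f_\varphi$ vanishes only at $\varphi=\frac\pi4$.
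\end{proposition}

\begin{proof}
Suppose that $f=f_\varphi$ is minimal, so that $\Delta f=-2f$ and $A=\Ao$. The three components $w,x_3,x_4$ of $f$ are non-zero and map $R$ into the cones $\mathcal C$. By Lemma \ref{lem:PF} they are first eigenfunctions, so $\int|dF|^2dA\geq2\int|F|^2dA$ for every equivariant $F\colon M_\varphi\to\R^4$. For an equivariant conformal immersion $F\colon M_\varphi\to\Sp^3$, this says that $\Area(F)\geq\Area(f)$.

The function $\psi_0=\psi-k$ satisfies $\int\psi_0|A|^2dA=0$. By Lemma \ref{lem:type}(3) it is the normal speed of a variation through such immersions, so $Q(\psi_0)\geq0$. Put $\beta=H'-k$. Then
\[
L\psi_0=2\beta-k|A|^2,
\]
and integrating this equation gives $2\int\psi_0\,dA=2\beta\Area(f)-k\int|A|^2dA$. Therefore
\[
0\leq Q(\psi_0)=-2\beta\int\psi_0\,dA=\beta k\int|A|^2dA-2\beta^2\Area(f).
\]
Hence $\beta k\geq0$, that is, $H'k\geq k^2>0$.

So $H'$ has the same strict sign at every zero of $H$. A function on an interval with this property has at most one zero, and $H$ vanishes at $\frac\pi4$.
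\end{proof}

The proof of Theorem \ref{MT} is complete.

\subsection{Willmore energy}

\begin{proof}[Proof of Theorem \ref{MT2}]
The area element varies by $-2H\psi\,dA$, so
\[
\W'=H\int\big(L\psi-2(H^2+1)\psi\big)\,dA=Hk\int|\Ao|^2dA .
\]
By Proposition \ref{prop:H}, this has no zero on $(0,\frac\pi4)$. Since $\W<8\pi$ and $\W\to8\pi$ as $\varphi\to0$, the energy is strictly decreasing there.

Let $\tilde f$ be any equivariant conformal immersion of $M_\varphi$, with Gauss map $\tilde\Psi$. By \eqref{eq:energy} and the admissibility of $f_\varphi$,
\[
4\W(\tilde f)-4\W(f_\varphi)=Q(\tilde\Psi)\geq0 .\qedhere
\]
\end{proof}

\appendix

\section{The Li--Yau inequality with boundary}\label{app:LY}

\begin{proof}[Proof of Lemma \ref{lem:LY}]
Let $X=f-x$ and $\vec H=\frac12\Delta f$, so that $|\vec H|^2=H^2+1$. Let $X^\perp$ be the part of $X$ normal to the surface in $\R^4$. Away from $f^{-1}(x)$,
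\[
\Delta\log|X|=\frac{2|X^\perp|^2}{|X|^4}+\frac{2\langle\vec H,X^\perp\rangle}{|X|^2}\geq-\tfrac12|\vec H|^2 .
\]
Integrate over $\Sigma$ with small discs around the points of $f^{-1}(x)$ removed. In the limit, each disc contributes $-2\pi$ to the left hand side, and $\partial\Sigma$ contributes at most $\int_{\partial\Sigma}|X|^{-1}ds$.
\end{proof}

\section{First eigenfunctions}\label{app:PF}

\begin{proof}[Proof of Lemma \ref{lem:PF}]
Define $F\colon E\to\mathcal C$ by $F(t)=|t|$ if $E=\R$, and by
\[
F(\rho e^{\ii\theta})=\rho\exp\Big(\ii\min\big\{\tfrac\pi n,\operatorname{dist}(\theta,\pi\Z)\big\}\Big)
\]
if $E=\C$. This map is $1$-Lipschitz, preserves norms, and maps the fixed space of each $r_j$ into itself.

Let $\eta$ be any first eigenfunction. Then $F\circ\eta|_R$ extends to an equivariant Lipschitz map $\tilde\eta$ with $|\tilde\eta|=|\eta|$ and $|d\tilde\eta|\leq|d\eta|$. So $\tilde\eta$ is also a first eigenfunction.

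Let $U$ be the interior of $R$ if $E=\R$, and the interior of $R\cup r_1R$ if $E=\C$. Since $n\geq3$, we have $\Re\tilde\eta\geq\frac12|\eta|$ on $U$. By the strong maximum principle $\Re\tilde\eta>0$ on $U$, so $\eta$ has no zeros in $U$. Fix a point $o\in U$, taken on $S_1$ if $E=\C$. Then $\eta\mapsto\eta(o)$ is an injective linear map from the first eigenspace to $\R$. Hence the first eigenvalue is simple.

Finally, any two non-zero vectors of $\mathcal C$ have positive inner product. So an eigenfunction that maps $R$ into $\mathcal C$ is not orthogonal to $\tilde\eta$, and it must belong to the first eigenvalue.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CHHT} S. Charlton, L. Heller, S. Heller, M. Traizet, \emph{Minimal surfaces and alternating multiple zetas}, arXiv:2407.07130.

\bibitem{EL} J. Eells, L. Lemaire, \emph{Deformations of metrics and associated harmonic maps}, Proc. Indian Acad. Sci. Math. Sci. 90 (1981), 33--45.

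\bibitem{EM} N. Ejiri, M. Micallef, \emph{Comparison between second variation of area and second variation of energy of a minimal surface}, Adv. Calc. Var. 1 (2008), 223--239.

\bibitem{HH} L. Heller, S. Heller, \emph{Free and constrained Willmore minimizers of high genus in the 3-sphere}, arXiv:2612.20883.

\bibitem{HHT} L. Heller, S. Heller, M. Traizet, \emph{Area estimates for high genus Lawson surfaces via DPW}, arXiv:1907.07139.

\bibitem{HHT2} L. Heller, S. Heller, M. Traizet, \emph{Complete families of embedded high genus CMC surfaces in the 3-sphere}, with an appendix by S. Charlton, arXiv:2108.10214.

\bibitem{HS} S. Heller, N. Schmitt, \emph{Deformations of symmetric CMC surfaces in the 3-sphere}, arXiv:1305.4107.

\bibitem{KW} N. Kapouleas, D. Wiygul, \emph{The index and nullity of the Lawson surfaces $\xi_{g,1}$}, Camb. J. Math. 8 (2020), arXiv:1904.05812.

\bibitem{KKMS} M. Karpukhin, R. Kusner, P. McGrath, D. Stern, \emph{Embedded minimal surfaces in $\Sp^3$ and $\mathbb B^3$ via equivariant eigenvalue optimization}, arXiv:2402.13121.

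\bibitem{Kusner} R. Kusner, \emph{Comparison surfaces for the Willmore problem}, Pacific J. Math. 138 (1989), 317--345.

\bibitem{KuW} R. Kusner, P. Wang, \emph{Willmore stability of minimal surfaces in the $n$-sphere}, arXiv:2611.26238.

\bibitem{Lawson} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970), 335--374.

\bibitem{LY} P. Li, S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. 69 (1982), 269--291.

\bibitem{MR1} S. Montiel, A. Ros, \emph{Minimal immersions of surfaces by the first eigenfunctions and conformal area}, Invent. Math. 83 (1986), 153--166.

\bibitem{MR2} S. Montiel, A. Ros, \emph{Schr\"odinger operators associated to a holomorphic map}, Lecture Notes in Math. 1481, Springer, 1991, 147--174.

\bibitem{RR} M. Ritor\'e, A. Ros, \emph{Stable constant mean curvature tori and the isoperimetric problem in three space forms}, Comment. Math. Helv. 67 (1992), 293--305.

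\bibitem{RV} E. Ruh, J. Vilms, \emph{The tension field of the Gauss map}, Trans. Amer. Math. Soc. 149 (1970), 569--573.

\bibitem{SU} J. Sacks, K. Uhlenbeck, \emph{The existence of minimal immersions of 2-spheres}, Ann. of Math. 113 (1981), 1--24.

\bibitem{SS} E. Sandier, I. Shafrir, \emph{On the uniqueness of minimizing harmonic maps to a closed hemisphere}, Calc. Var. Partial Differential Equations 2 (1994), 113--122.

\bibitem{Simon} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. 1 (1993), 281--326.

\bibitem{Tromba} A. J. Tromba, \emph{Teichm\"uller theory in Riemannian geometry}, Birkh\"auser, 1992.

\end{thebibliography}

\end{document}
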